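\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{secc}{}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rema}{Remark}
\newtheorem{defn}{Definition}
\newtheorem{cor}{Corollary}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Leb}{\mathrm{Leb}}

\begin{document}
\title{On the ergodicity of planar cocycles over the skew shift.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_\theta(x,y)=(x+\theta,y+2x+\theta)$, and let $\Phi:\T^2\to\R^2$ be real-analytic with zero mean in $y$. We prove that, for every irrational $\theta$, the skew product $(p,z)\mapsto(T_\theta p,z+\Phi(p))$ is ergodic unless a nonzero linear form of $\Phi$ is a coboundary. This obstruction can be read off the Fourier coefficients. The same holds for $C^\infty$ cocycles with values in $\R$ for every irrational $\theta$, with values in $\R^2$ if $\theta$ is not of constant type, and with values in any $\R^d$ if $\theta$ is Liouville. Fayad's theorem on Weyl sums is the case $\Phi=e^{2\pi iy}$, for a class of $\theta$ of measure zero.
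\end{abstract}

\maketitle

\begin{secc}\rm
Let $m$ be the Haar measure on $\T^2=\R^2/\Z^2$, and write $e(y)=e^{2\pi iy}$. Fix an irrational $\theta$ and put
$$T(x,y)=(x+\theta,y+2x+\theta),\qquad\text{so that}\qquad T^n(x,y)=(x+n\theta,y+2nx+n^2\theta).$$
A function $\Phi:\T^2\to\R^d$ defines the skew product
$$f_{\theta,\Phi}:\T^2\times\R^d\to\T^2\times\R^d,\qquad (p,z)\mapsto(Tp,z+\Phi(p)),$$
which preserves the infinite measure $m\times\Leb$. We call $\Phi$ {\it centered} if it is $C^\infty$ and $\int\Phi(x,y)\,dy=0$ for every $x$.

\begin{defn}\rm
For a real centered function $W$, let
$$\D(W)=\sum_{k\neq0}\ \sum_{0\le j<2|k|}\Big|\sum_{n\in\Z}\widehat W(j+2kn,k)\,e\big(-(jn+kn^2)\theta\big)\Big|^2 .$$
A centered $\Phi$ is {\it nondegenerate} if $\D(\lambda\circ\Phi)>0$ for every nonzero linear form $\lambda$ on $\R^d$.
\end{defn}

The inner sums are Katok's invariant distributions \cite{katok}.

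\begin{theorem}\label{main}
Let $\theta$ be any irrational number, and let $\Phi:\T^2\to\R^2$ be centered and real-analytic. The following are equivalent: $f_{\theta,\Phi}$ is ergodic; no nonzero linear form of $\Phi$ is a measurable coboundary; $\Phi$ is nondegenerate.
\end{theorem}

Analyticity is needed only when $\theta$ is of constant type, that is, when its partial quotients are bounded.

\begin{theorem}\label{smooth}
Let $\theta$ be irrational, and let $\Phi:\T^2\to\R^d$ be centered and nondegenerate. Then $f_{\theta,\Phi}$ is ergodic in each of the following cases:
\begin{itemize}
\item[(a)] $d=1$;
\item[(b)] $d=2$ and $\theta$ is not of constant type;
\item[(c)] $d=2$ and the first coordinate of $\Phi$ is real-analytic;
\item[(d)] $d$ is arbitrary and $\theta$ is a Liouville number.
\end{itemize}
\end{theorem}
\end{secc}

\begin{secc}\rm
For $\Phi=e(y)$ the Birkhoff sums are the Weyl sums $e(y)\sum_{k<n}e(k^2\theta+2kx)$, whose density in $\C$ was studied by Forrest \cite{forrest1,forrest2}. Fayad \cite{fayad} proved that this cocycle is ergodic when the partial quotients of $\theta$ satisfy $\sum1/a_n<\infty$ and $\liminf q^{3+\eps}\|q\theta\|=0$ for some $\eps>0$. He deduced ergodicity for a residual set of $\theta$, and Greschonig, Nerurkar and Voln\'y \cite{gnv} also obtained a residual set. These proofs use very good rational approximations of $\theta$. They also use the fact that a translation in $y$ rotates the cocycle. We need neither, and the unit circle can be replaced by any analytic loop.

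\begin{cor}
Let $\theta$ be irrational. Let $\varphi:\T\to\C$ be real-analytic, of mean zero, and with image not contained in a line. Then $f_{\theta,\varphi(y)}$ is ergodic, and for almost every $(x,y)$ the sequence
$$\sum_{k=0}^{n-1}\varphi(k^2\theta+kx+y),\qquad n=1,2,\ldots,$$
is dense in $\C$.
\end{cor}

\begin{proof}
Here $\D(\lambda\circ\varphi)=\int(\lambda\circ\varphi)^2>0$, so Theorem \ref{main} applies. An invertible ergodic map of a nonatomic space is conservative. Hence almost every forward orbit is dense.
\end{proof}

For a general planar $\Phi$ even recurrence has to be proved. The sums have $L^2$ norm of order $\sqrt n$, which is the critical size in dimension two. The criterion of Conze \cite{conze} and Schmidt \cite{schmidt2} gives recurrence under a central limit theorem. There is no such theorem here: for $\theta$ of constant type the normalized sums are bounded.
\end{secc}

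\begin{secc}\rm
Two remarks describe the scope of the theorems.

\begin{rema}\label{open}\rm
One planar case is not settled: $\theta$ of constant type and $\Phi$ only $C^\infty$. There we prove that a nondegenerate $f_{\theta,\Phi}$ is ergodic if and only if it is conservative. We make no claim when $d\ge3$ and $\theta$ is not Liouville.
\end{rema}

\begin{rema}\label{mean}\rm
Theorem \ref{smooth} remains true if one adds to $\Phi$ any smooth function $\psi(x)$ of mean zero. If $\theta$ is not Liouville, $\psi$ is a smooth coboundary. The Liouville case is covered in \S\ref{proof}.
\end{rema}
\end{secc}

\begin{secc}\rm
We collect the estimates that we need on the sums $S_nF=\sum_{i<n}F\circ T^i$. Let $a_l$ be the partial quotients of $\theta$. By a {\it denominator} we mean the denominator $q_l$ of a convergent. Constants $c,C>0$ may depend on the fixed functions and sets under discussion, but not on points, on times, or on the parameters $q,A,L$ below.

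\vspace{0.2cm}
\noindent{\bf Theorem} \cite[Theorem 6]{fjk}. {\sl If $|\alpha-p/q|\le q^{-2}$ with $p,q$ coprime, then for all $\xi\in\R$ and $n\geq 1$
$$\Big|\sum_{i<n}e(i^2\alpha+i\xi)\Big|\le C\big(n/\sqrt q+\sqrt q\big),$$
where $C$ is absolute.}
\vspace{0.2cm}

The characters $e_{j,k}=e(jx+ky)$ satisfy
\begin{equation}\label{char}
e_{j,k}\circ T^n=e\big((jn+kn^2)\theta\big)\,e_{j+2kn,k}.
\end{equation}
Let $q$ be a denominator and $k\ne0$. Dirichlet's theorem gives a reduced fraction $p'/q'$ with $q'\le2q$ and $|q'k\theta-p'|<1/(2q)$, which forces $|k|q'\ge q$. Hence, for every centered $W$,
\begin{equation}\label{sup}
|S_ne_{j,k}|\le C\sqrt{|k|}\,\big(n/\sqrt q+\sqrt q\big),\qquad |S_nW|\le C\big(n/\sqrt q+\sqrt q\big).
\end{equation}

Say that $(L,A)$ is {\it tame} if $A\ge2$ and $a_{l+1}\le A$ whenever $q_l\le L$. In that case $[n/(A+1),n]$ contains a denominator for $1\le n\le L$, and $\|j\theta\|\ge c/(A|j|)$ for $0<|j|\le L$. So every smooth $g$ satisfies
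\begin{equation}\label{tame}
\Big|S_ng-n\int g\Big|\le C\|g\|_{C^3}\sqrt{An},\qquad n\le L .
\end{equation}

By (\ref{char}), the correlations $\int W\cdot W\circ T^n$ of a real centered $W$ decay faster than any power, and their sum over $n\in\Z$ is $\D(W)$. Thus
\begin{equation}\label{var}
\|S_nW\|_2^2=n\D(W)+O(1).
\end{equation}
In particular $W$ is an $L^2$ coboundary if $\D(W)=0$. Note also that $\D(W)>0$ implies $\D(\partial_yW)>0$.

\begin{lemma}\label{cusp}
Let $W$ be centered and $\eps>0$. There is $B$ such that, for every $l$,
$$m\Big(\max_{n\le4q_l\sqrt{a_{l+1}}}|S_nW|>B\sqrt{q_l}\Big)\le\eps .$$
\end{lemma}

\begin{proof}
Write $q=q_l$ and $a=a_{l+1}$. For $k\neq0$ let $M=\max_{n\le4q\sqrt a}|S_ne_{j,k}|$. By (\ref{char}),
$$e_{j,k}\circ T^{i+q}=\omega\,e(2kiq\theta)\,e_{j,k}\circ T^i,\qquad\omega=e\big(2kqx+(jq+kq^2)\theta\big).$$
Sum over $i<n$. Use (\ref{sup}) on the left, and Abel summation with $\|q\theta\|\le1/(aq)$ on the right. This gives
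$$\big(|\omega-1|-C|k|/\sqrt a\big)M\le C\sqrt{|k|q}.$$
Outside a set of measure $\eps$ we have $|\omega-1|\ge\rho:=c\eps(|j|+|k|)^{-3}$ for all $(j,k)$. If $C|k|/\sqrt a\le\rho/2$, it follows that $M\le C\sqrt{|k|q}/\rho$. Otherwise (\ref{sup}) gives $M\le C\sqrt{|k|aq}\le C|k|^{3/2}\sqrt q/\rho$. Now sum against $|\widehat W(j,k)|$.
\end{proof}
\end{secc}

\begin{secc}\label{ess}\rm
We turn to the proof of Theorem \ref{smooth}.

\begin{defn}\rm
A vector $z$ is an {\it essential value} of $\Phi$ if, whenever $m(X)>0$ and $\eps>0$, there is $n\in\Z$ with $m(X\cap T^{-n}X\cap\{|S_n\Phi-z|<\eps\})>0$.
\end{defn}

The essential values form a closed subgroup $E\subset\R^d$, and every measurable $f_{\theta,\Phi}$-invariant function is invariant under translation by $E$ (see \cite{schmidt} or \cite[\S8.2]{aaronson}). If $E$ is not discrete, it contains a line. Invariant functions then descend to the quotient cocycle in $\R^{d-1}$, which is again nondegenerate. By induction on $d$, starting from the ergodicity of $T$, it suffices to show in each of the cases (a)--(d) that $E$ is not discrete.

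{\it We assume from now on that $E$ is discrete.} After multiplying $\Phi$ by a constant, $E$ is disjoint from the compact set $\{1\le|z|\le3\}$. By \cite[Lemma 3.8]{schmidt} there is then a set $G_0$ of positive measure with
\begin{equation}\label{lac}
m\big(G_0\cap T^{-n}G_0\cap\{1\le|S_n\Phi|\le3\}\big)=0\qquad\text{for all }n.
\end{equation}
Almost every point of $G_0$ is a density point with respect to rectangles with sides parallel to the axes (the strong density theorem \cite{saks}). By Egorov's theorem this holds uniformly on a set $G\subset G_0$ of positive measure. We call $n\ge1$ a {\it return} of $p$ if
$$p\in G,\qquad T^np\in G,\qquad|S_n\Phi(p)|\le1.$$

The plan is as follows. Property (\ref{lac}) forces $S_n\Phi$ to be almost constant near a return (Lemma \ref{flat}). This limits how often the sums can visit one place (Lemma \ref{mult}), which is enough for (a) and (d). In the plane it also makes long returns rare (Proposition \ref{rare}). That is incompatible with large partial quotients, and it implies transience when the partial quotients are bounded. Transience is excluded by a geometric argument in the appendix.
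\end{secc}

\begin{secc}\rm
As in \cite{fayad}, we look for essential values on thin rectangles. Here their size is adapted to the return.

\begin{lemma}\label{flat}
Let $\eps>0$. If $n$ is large enough and is a return of $p$, then
$$\Big|\sum_{k<n}(k/n)^i\,\partial_y^r\Phi(T^kp)\Big|\le n^\eps,\qquad0\le i\le r\le3 .$$
\end{lemma}

\begin{proof}
Put
$$F(u,v)=S_n\Phi\big(p+(\tfrac u{2n},v)\big)=\sum_{k<n}\Phi\big(T^kp+(\tfrac u{2n},v+\tfrac knu)\big).$$
Its derivatives of any fixed order are $O(n)$. Let $\delta=n^{-\eps/4}$. A Taylor polynomial $P$ of $F$ at $0$, of degree depending only on $\eps$, satisfies $|F-P|\le1/4$ on $[-\delta,\delta]^2$.

Suppose that $|P|>2$ somewhere on this square. As $|P(0)|\le1$, there is $\delta'<\delta$ such that the maximum of $|P|$ on $[-\delta',\delta']^2$ equals $2$. The degree is fixed, so $|P|\ge3/2$ on a proportion $c(\eps)>0$ of the smaller square. Thus $1\le|S_n\Phi|\le3$ on a proportion $c(\eps)$ of the rectangle
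$$R=p+[-\tfrac{\delta'}{2n},\tfrac{\delta'}{2n}]\times[-\delta',\delta'].$$
The set $T^nR$ lies in the rectangle centered at $T^np$ with the same width and twice the height. Since $p,T^np\in G$, the proportion of $R$ covered by $G_0\cap T^{-n}G_0$ tends to $1$ uniformly as $n\to\infty$. This contradicts (\ref{lac}).

Hence $|P|\le2$ on $[-\delta,\delta]^2$, and $\partial_u^i\partial_v^{r-i}F(0)=O(\delta^{-3})$. This derivative differs by $O(1)$ from the sum in the statement.
\end{proof}
\end{secc}

\begin{secc}\label{seven}\rm
Let $V=\partial_y\Phi$. For a denominator $q$, put
$$G_q=\{p\in G:\ T^hp\in G\text{ and }|S_hV(p)|\ge q^{1/3}\text{ for some }1\le h\le q\}.$$

\begin{lemma}\label{mult}
Fix $\kappa$, and let $q$ be large. For every $p$ and every set $\Delta\subset\R^d$ of diameter at most $1/2$, an interval of length $q^\kappa$ contains at most $q^{11}$ times $n$ with $T^np\in G_q$ and $S_n\Phi(p)\in\Delta$.
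\end{lemma}

\begin{proof}
Suppose there are more. Sort them by the value of $h$ and by the square of side $q^{-3}$ containing $T^np$. Some class contains two times $a<b$ with $n:=b-a\ge q^4$. The functions $S_h\Phi$ are $Cq^2$-Lipschitz, so
$$S_n\Phi(T^{a+h}p)-S_n\Phi(T^ap)=S_h\Phi(T^bp)-S_h\Phi(T^ap)=O(1/q).$$
Thus $n$ is a return of both $T^ap$ and $T^{a+h}p$. By Lemma \ref{flat}, the sums of $(k-a)V(T^kp)$ over $[a,b)$ and over $[a+h,b+h)$ are both $O(n^{1+\eps})$. Their difference is $nS_hV(T^bp)+O(q^2)$. Therefore $q^{1/3}\le Cq^{\kappa\eps}$, which is false for $\eps=1/(4\kappa)$.
\end{proof}

\begin{lemma}\label{many}
There are $c_0>0$ and $G'\subset G$ such that, for all large denominators $q$:
\begin{itemize}
\item[(i)] $m(G_q\cap G')\ge c_0$;
\item[(ii)] if $(\ell,A)$ is tame and $\ell\ge Aq^9$, every $p\in G'$ visits $G_q$ at least $c_0\ell$ times before time $2\ell$.
\end{itemize}
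\end{lemma}

\begin{proof}
The function $g=|S_qV|^2/q$ satisfies $g\le C$ by (\ref{sup}), $\int g\ge c$ by (\ref{var}), and $\|g\|_{C^3}\le Cq^4$. So for some $c_1>0$ the set $F_q=\{g\ge c_1\}$ has measure at least $c_1$. By (\ref{tame}) we may also assume that, in the situation of (ii), every orbit segment of length $\ell$ visits $F_q$ at least $c_1\ell$ times.

Fix $R$ such that $G^+=\bigcup_{0\le k<R}T^{-k}G$ has measure greater than $1-c_1/8$. Suppose $p\in F_q\cap G^+\cap T^{-(q-R)}G^+$. Then $p$ visits $G$ at a time $k\in[0,R)$ and at a time in $[q-R,q)$, so $T^kp\in G_q$. Hence $m(G_q)\ge2c_0$, where $c_0=c_1/(4R)$.

By the theorems of Birkhoff and Egorov, there is $G'\subset G$ with $m(G\setminus G')<c_0$ on which the frequency of visits to $G^+$ converges uniformly. This gives (i). The same count along the orbit of $p\in G'$ gives (ii).
\end{proof}
\end{secc}

\begin{secc}\rm
In this section and the next, $d=2$. Let $W$ be the first coordinate of $\partial_y^3\Phi$, so that $\D(W)>0$. Put
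$$U_h=\sum_{n=1}^hS_nW=\sum_{k<h}(h-k)\,W\circ T^k .$$
Given $L$, let $\HH$ be the set of powers of $2$ in $[L^{0.87},L^{0.89}]$. We show that for most points $U$ stays large on whole intervals of times, at many scales.

\begin{lemma}\label{gaps}
There are $\eta,c_2\in(0,1)$ with the following property. Let $(L,A)$ be tame, with $\log A/\log L$ small enough. For every $p$ outside a set of measure $C\log A/\log L$, at least $c_2|\HH|$ elements $h\in\HH$ satisfy
$$g_h(p):=\min_{h\le n\le(1+\eta)h}|U_n(p)|\ge L^{1.28}.$$
\end{lemma}

\begin{proof}
Call $h$ {\it low} if $q_l\le h\le2q_l\sqrt{a_{l+1}}$ for some $l$. For each low $h\in\HH$ fix such an $l$ and write $q=q_l$. Since $q_{l+1}\le2a_{l+1}q_l$, at least half of the powers of $2$ in each $[q_l,q_{l+1})$ are low. So at least a third of $\HH$ is low.

{\it One scale.} We claim that, for suitable $\eta,c_3>0$ and every low $h\in\HH$,
\begin{equation}\label{one}
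m(g_h\ge c_3h\sqrt q)\ge c_3 .
\end{equation}
By (\ref{sup}) and (\ref{var}), $m(|S_qW|\ge c_4\sqrt q)\ge c_4$ for some $c_4>0$. Let $W^*$ be the maximum in Lemma \ref{cusp}, and choose $B$ with $m(W^*>B\sqrt q)\le c_4/2$. We have
$$U_h\circ T^q-U_h=-hS_qW+\sum_{n=h+1}^{h+q}S_nW-\sum_{n=1}^qS_nW.$$
If $h\ge4Bq/c_4$, this has modulus at least $c_4h\sqrt q/2$ on a set of measure $c_4/2$. If $h<4Bq/c_4$, then $|U_h|\le Ch\sqrt q$ by (\ref{sup}), while $\|U_h\|_2^2\sim\D(W)h^3/3$. In both cases $m(|U_h|\ge ch\sqrt q)\ge c$. Finally $g_h\ge|U_h|-\eta hW^*$, so a second use of Lemma \ref{cusp} gives (\ref{one}) for small $\eta$.

{\it Distant scales are almost independent.} Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Put $\chi_h=\chi(g_h/(c_3h\sqrt q))$. Since $q\ge h/(2\sqrt A)$, the inequality $\chi_h>0$ implies $g_h\ge L^{1.28}$. From (\ref{tame}), Abel summation and the identity $U_n\circ T^i-U_n=\sum_{k=1}^n(S_iW\circ T^k-S_iW)$, we get
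$$|\partial_x\chi_h|\le CAh,\qquad|\chi_h\circ T^i-\chi_h|\le CA\sqrt{i/h}\quad(0\le i\le h).$$
The first bound implies that, for every denominator $n$,
\begin{equation}\label{mean2}
\Big\|\frac1nS_n\chi_h-\int\chi_h\Big\|_2\le C\sqrt{Ah/n}.
\end{equation}
For the part $\int\chi_h\,dy$ this follows from the Denjoy--Koksma inequality. By (\ref{char}) and Cauchy--Schwarz, the remaining part contributes to the square of the norm at most
$$\frac1n\sum_{k\neq0}\Big(\sum_j|\widehat\chi_h(j,k)|\Big)^2\le\frac{CAh}n\sum_{j,k}\Big(1+\frac{j^2}{(Ah)^2}\Big)|\widehat\chi_h(j,k)|^2\le\frac{CAh}n .$$

For low $h<h'$, take a denominator $n$ between $\sqrt{hh'}/(A+1)$ and $\sqrt{hh'}$. Averaging along $n$ iterates, we obtain
$$|\mathrm{Cov}(\chi_h,\chi_{h'})|\le C\sqrt{Ah/n}+CA\sqrt{n/h'}\le CA(h/h')^{1/4}.$$
The covariances are also at most $1$. So the sum of $\chi_h$ over the low $h\in\HH$ has variance at most $C|\HH|\log A$, and its mean is at least $c_3|\HH|/3$. Chebyshev's inequality completes the proof.
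\end{proof}

The next lemma is a discrete form of the dimension bound for mean porous sets \cite{kr}. The entropy argument is standard; compare \cite{shmerkin}.

\begin{lemma}\label{porous}
There is $\alpha=\alpha(\eta,c_2)>0$ such that the following holds for large $L$ and $\ell=\lfloor L^{0.9}\rfloor$. Let $K\subset[0,\ell)\cap\Z$. Suppose that each $a\in K$ satisfies $K\cap[a+h,a+(1+\eta)h]=\emptyset$ for at least $c_2|\HH|$ elements $h\in\HH$. Then $|K|\le\ell L^{-\alpha}$.
\end{lemma}

\begin{proof}
Give $K$ the uniform probability. For a power of two $h\le\ell$, let $D(h)$ be $\log h$ plus the entropy of the partition into dyadic intervals of length $h$. Then $D$ is nondecreasing, and $\log|K|\le D\le\log2\ell$.

Fix a power of two $M\ge\max(2/\eta,8/c_2)$. Call a dyadic interval of length $Mh$ {\it balanced} if each of its $M^2$ dyadic subintervals of length $h/M$ has conditional mass in $[M^{-2}/2,2M^{-2}]$. On an unbalanced interval the conditional entropy is at most $2\log M-\delta$, where $\delta=\delta(M)>0$. So the unbalanced intervals have total mass at most $(D(Mh)-D(h/M))/\delta$.

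In a balanced interval, a point with a gap at scale $h$ lies within $2h$ of the right end. Such points have conditional mass at most $4/M\le c_2/2$. Summing over $h\in\HH$ gives $c_2|\HH|/2\le C(M)\log(2\ell/|K|)$.
\end{proof}
\end{secc}

\begin{secc}\rm
Call a return $n$ of $p$ {\it good} if $p$ and $T^np$ belong to $G'$.

\begin{prop}\label{rare}
Let $d=2$. There is $C_0$ such that, if $(L,A)$ is tame and $L\ge A^{C_0}$, the set of points having a good return in $[L,L^{1.1}]$ has measure at most $C_0\log A/\log L$.
\end{prop}

\begin{proof}
Let $\ell=\lfloor L^{0.9}\rfloor$ and $\gamma=\min(\alpha/24,1/25)$. If $C_0$ is large, then $L$ is large, $A\le L^{\gamma/2}$, and there is a denominator $q\in[L^{\gamma/3},L^\gamma]$. Let $Y$ be the set in the statement, minus the exceptional set of Lemma \ref{gaps}. It suffices to show that every $p$ has at most $\ell L^{-\alpha/2}$ times $a\in[0,\ell)$ with $T^ap\in Y$, for then $m(Y)\le L^{-\alpha/2}$.

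For each such $a$, choose $b(a)$ so that $b(a)-a\in[L,L^{1.1}]$ is a good return of $T^ap$. Group the times $a$ according to the block $[i\ell,(i+1)\ell)$ containing $b(a)$.

{\it There are few groups.} By Lemma \ref{many}, each interval $[b(a),b(a)+2\ell)$ contains $c_0\ell$ visits to $G_q$. At these times $|S_n\Phi(p)|\le C\sqrt{A\ell}$, by (\ref{tame}). This disc is covered by $CA\ell$ sets of diameter $1/2$. By Lemma \ref{mult} there are at most $CAq^{11}\le L^{\alpha/2}$ groups.

{\it Each group is small.} Let $a<a'$ belong to one group. Write $b=b(a)$, $b'=b(a')$, $n=b-a$, and
$$P(k)=(a'-k)(b-k)^2 .$$
By Lemma \ref{flat}, the sums of $P(k)W(T^kp)$ over $[a,b)$ and over $[a',b')$ are $O(n^{3.1})$. Between $b$ and $b'$, the size and the total variation of $P$ are $O(n\ell^2)$. The same is true of $P(k)-n^2(a'-k)$ on $[a,a')$. Subtract the two sums, and use Abel summation and (\ref{tame}):
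$$|U_{a'-a}(T^ap)|\le C\big(n^{1.1}+\ell^2\sqrt{A\ell}/n\big)\le CL^{1.26}<L^{1.28}.$$
So $a'-a\notin[h,(1+\eta)h]$ for each of the scales $h$ that Lemma \ref{gaps} provides at $T^ap$. By Lemma \ref{porous}, the group has at most $\ell L^{-\alpha}$ elements.
\end{proof}

The last ingredient is proved in the appendix. It does not use the assumption made in \S\ref{ess}.

\begin{prop}\label{rec}
Let $\theta$ be of constant type, and let $\Phi:\T^2\to\R^2$ be centered with real-analytic first coordinate. Then there are no set $X$ of positive measure and integer $n_0$ such that
\begin{equation}\label{trans}
p\in X,\quad T^np\in X,\quad n\ge n_0\quad\Longrightarrow\quad|S_n\Phi(p)|>1 .
\end{equation}
\end{prop}
\end{secc}

\begin{secc}\label{proof}{\it Proof of Theorems \ref{main} and \ref{smooth}.} \rm
We contradict the assumption that $E$ is discrete. We shall use the following consequence of invariance: if $m(Y)\ge c$, the points that visit $Y$ at least $cN/2$ times before time $N$ form a set of measure at least $c/2$.

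{\it Liouville $\theta$.} Let $\kappa=d+12$. Take a large $q=q_l$ with $a_{l+1}\ge q^{2\kappa}$, and put $N=q^\kappa$. By Lemmas \ref{cusp} and \ref{many}, some point visits $G_q$ at least $cN$ times before time $N$, while its sums stay in a ball of radius $Cq$. Some set of diameter $1/2$ then receives $cq^{12}$ of these visits. This contradicts Lemma \ref{mult} and proves (d).

The argument allows an additional term $\psi(x)$ as in Remark \ref{mean}. Indeed, the Fourier series gives $S_q\psi=O(q^{-\kappa})$, so $S_n\psi=O(q)$ for $n\le N$, and \S\S\ref{ess}--\ref{seven} are unaffected.

From now on $\theta$ is not Liouville. There is then $\beta>0$ such that $[M^\beta,M^{1/30}]$ contains a denominator $q(M)$ for every large $M$.

{\it The case $d=1$.} Let $N$ be a large denominator and $q=q(N)$. By (\ref{sup}), all sums up to time $N$ are $O(\sqrt N)$. So along some orbit an interval of length $1/2$ receives $c\sqrt N>q^{11}$ visits to $G_q$. This contradicts Lemma \ref{mult} and proves (a).

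{\it The case $d=2$, with unbounded partial quotients.} Let $A=a_{l+1}$ be large and greater than all earlier partial quotients. Put $N=\lfloor q_l\sqrt A\rfloor$ and $q=q(A)$. The pair $(N,A)$ is tame. Fix $\kappa=22C_0/c_0$, and apply Proposition \ref{rare} to all the numbers $L=A^{\kappa(1.1)^i}\le N$, $i\ge0$. The points with a good return in $[A^\kappa,N]$ have total measure at most $11C_0/\kappa=c_0/2$. Removing them from $G_q\cap G'$ leaves a set $Y$ with $m(Y)\ge c_0/2$.

By Lemma \ref{cusp}, some point visits $Y$ at least $cN$ times before time $N$, while its sums stay in a disc of radius $C\sqrt{q_l}$. Some set of diameter $1/2$ receives $c\sqrt A>q^{11}$ of these visits. The difference of any two of these times is a good return of a point of $Y$. So they all lie in an interval of length $A^\kappa\le q^{\kappa/\beta}$. This contradicts Lemma \ref{mult} and proves (b).

{\it The case $d=2$, with bounded partial quotients.} Now $A$ can be fixed. By Proposition \ref{rare} and the Borel--Cantelli lemma, almost every point of $G'$ has finitely many good returns. Thus (\ref{trans}) holds for some $X\subset G'$ of positive measure. This is impossible if $f_{\theta,\Phi}$ is conservative, which justifies Remark \ref{open}. In case (c) it is impossible by Proposition \ref{rec}. Theorem \ref{smooth} is proved.

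For Theorem \ref{main}, nondegeneracy implies ergodicity by (c). If $\lambda\circ\Phi=g\circ T-g$ with $\lambda\neq0$, then $\lambda(z)-g(p)$ is a nonconstant invariant function. Finally, a degenerate $\Phi$ has such a form $\lambda$, by (\ref{var}). \hfill$\Box$
\end{secc}

\vspace{0.3cm}
\noindent{\sc Appendix:} {\sl Proof of Proposition \ref{rec}.}
\vspace{0.2cm}

Assume (\ref{trans}). We show that the scaling limits of the sums are plane-filling curves, which move without overlap as the starting point varies. Pieces in contact can then only slide along straight lines, and this fails at a triple point. Scaling limits of theta sums are studied in \cite{cm}; here we need only compactness. We write $B_R$ for the open disc of radius $R$ about $0$.

\vspace{0.2cm}
\noindent{\bf A.1.} Extend $S_n\Phi$ to $n\in\Z$ as a cocycle, and to real $n$ by linear interpolation. For real $N\ge1$, a {\it time} $s\in\R$ and a {\it parameter} $t=(u,v)\in\R^2$, put
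$$Z_{p,N}(s;t)=N^{-1/2}S_{Ns}\Phi\big(p+(\tfrac u{2N},v)\big).$$
By (\ref{tame}) and Abel summation, these functions satisfy
\begin{equation}\label{holder}
\big|\partial_t^\beta\big(Z(s;t)-Z(s';t)\big)\big|\le C_\beta(1+|s|+|s'|)^{|\beta|}\,|s-s'|^{1/2}
\end{equation}
for every multi-index $\beta$. Their locally uniform limits as $N\to\infty$, with $p$ allowed to vary, form a compact metrizable space $\Omega_0$ on which (\ref{holder}) holds.

The first coordinate of $Z(s;\cdot)$ is real-analytic for $Z\in\Omega_0$. Indeed, apply (\ref{sup}) and Abel summation to each Fourier mode. This bounds the first coordinate of $Z_{p,N}(s;\cdot)$ on $\{|\mathrm{Im}\,t|<c/(1+|s|)\}$, uniformly in $p$ and $N$.

The space $\Omega_0$ is invariant under the maps
\begin{align*}
(\sigma_aZ)(s;u,v)&=Z(a+s;u,v-ua)-Z(a;u,v-ua),\\
(\tau_{t'}Z)(s;t)&=Z(s;t+t'),\\
(D_rZ)(s;u,v)&=r^{-1}Z(r^2s;u/r^2,v).
\end{align*}
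They correspond to iterating $p$, translating $p$, and replacing $N$ by $r^2N$. They generate a solvable group, since
\begin{equation}\label{comm}
\sigma_a\tau_{(u,v)}=\tau_{(u,v+ua)}\sigma_a,\qquad D_r\sigma_a=\sigma_{a/r^2}D_r,\qquad D_r\tau_{(u,v)}=\tau_{(r^2u,v)}D_r .
\end{equation}
The first $n$ multiples of $\theta$ are $C/n$-dense. So, given $p$, any point of $\T^2$ has the form $T^kp+(\xi,v)$ with $0\le k\le n$ and $|\xi|\le C/n$. In the limit, for all $Z\in\Omega_0$, $t$, $a$ and $L>0$,
\begin{equation}\label{trade}
\tau_t\sigma_aZ=\tau_{(u,v)}\sigma_sZ\qquad\text{for some }0\le s\le L,\ |u|\le C/L,\ v\in[0,1].
\end{equation}

Let $\mu_Z$ be the image of Lebesgue measure under $s\mapsto Z(s;0)$. By (\ref{holder}),
\begin{equation}\label{thick}
\mu_Z(B_R)\ge cR^2\qquad\text{for all }R>0 .
\end{equation}

\begin{lemma}\label{fill}
There are a nonempty compact invariant set $\Omega\subset\Omega_0$ and $\varrho>0$ such that, for every $Z\in\Omega$:
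\begin{itemize}
\item[(i)] $\mu_Z\le\varrho\,\Leb$;
\item[(ii)] for every nontrivial interval $I$ there is an open disc on which the image of $\Leb|_I$ under $Z(\cdot;t)$ equals $\varrho\,\Leb$, for all $t$ near $0$;
\item[(iii)] if $a\ne b$, the first coordinate of $Z(b;\cdot)-Z(a;\cdot)$ is not identically zero.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By (\ref{trans}), a square of side $1/2$ contains $S_n\Phi(p)$ for at most $n_0$ times $n$ with $T^np\in X$. By the ergodic theorem and a diagonal extraction, we can choose $p$ and $N_j\to\infty$ so that, for all rational $u,v$ and $s<s'$, the orbit of $p+(u/2N_j,v)$ visits $X$ during $[N_js,N_js']$ with frequency tending to $m(X)$. A limit $Z$ of $Z_{p,N_j}$ then satisfies $\mu_{\tau_tZ}\le C\,\Leb$ for rational $t$, hence for all $t$.

This condition is closed and invariant. Let $\Omega$ be a minimal closed invariant set on which it holds. The group is solvable, so $\Omega$ carries an ergodic invariant probability $\mathbb P$, which has full support by minimality.

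The flow $D_r$ alone is ergodic, by Mautner's argument. Indeed, a $D$-invariant $F\in L^2(\mathbb P)$ satisfies $\|F\circ\sigma_a-F\|_2=\|F\circ\sigma_{a/r^2}-F\|_2\to0$ as $r\to\infty$. In the same way $F$ is invariant under $\tau_{(u,0)}$, and hence under $\tau_{(0,v)}$ by (\ref{comm}).

For every $Z\in\Omega$ and almost every $a$, the point $Z(a;0)$ is a Lebesgue point of the density of $\mu_Z$. By $\sigma$-invariance, $\mu_{D_rZ}$ almost surely converges to a multiple of $\Leb$ as $r\to0$. Its law does not depend on $r$, so $\mu_Z$ itself is almost surely a multiple of $\Leb$. By ergodicity the factor is a constant $\varrho$, positive by (\ref{thick}). Since $\mathbb P$ has full support, (i) follows.

(ii) By (\ref{holder}) there is $\eps>0$ such that $Z(\cdot;0)$ moves by less than $1/2$ in time $\eps$. Choose $M$ so that the open set
$$\OO=\big\{Z\in\Omega:\ \Leb\{|s|\le M:|Z(s;0)|<1\}>\varrho\pi-\eps\big\}$$
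is nonempty. For $Z\in\OO$, no time $|s|\ge M$ is mapped into $B_{1/2}$, by (i). So the image of $\Leb|_{[-M,M]}$ equals $\varrho\,\Leb$ on $B_{1/2}$ for almost every $Z\in\OO$, and by continuity for every $Z\in\OO$.

Let $\mathcal U$ be the set of $Z$ such that every $\tau_{(0,v)}Z$ has a dilate $D_r\tau_{(0,v)}Z$ in $\OO$. It is invariant under $D_r$ and $\tau_{(0,v)}$, and it is open because $v$ ranges over a circle. It is also nonempty: almost surely, every $\tau_{(0,v)}Z$ with $v$ rational has a dilate in a fixed compact subset of $\OO$ of positive measure.

Let $Z\in\Omega$. By minimality some $\tau_t\sigma_aZ$ lies in $\mathcal U$. By (\ref{trade}) with $L$ large, so does some $\sigma_sZ$. Thus $D_r\sigma_sZ\in\OO$ for some $r$ and $s$, which by compactness can be bounded independently of $Z$. Apply this to $D_{r'}\sigma_{a'}Z$, with $a'$ interior to $I$ and $r'$ small. As $\OO$ is open, (ii) follows.

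(iii) By invariance we may take $a=0$ and $b=1$. Suppose that the first coordinate of $Z(1;\cdot)$ vanishes identically. By (\ref{trade}) and (\ref{holder}), the first coordinate of $(\sigma_{a'}Z)(1;0)$ is $O(\sqrt L)$ for all $a'$ and all $L>0$. So the first coordinate of $Z(\cdot;0)$ is periodic, and the curve lies in a strip. This contradicts (i) and (\ref{thick}).
\end{proof}

\noindent{\bf A.2.} A {\it strand} is a translate of a measure $\mu_Y$ with $Y\in\Omega$. Its support is connected and, as just seen, lies in no strip. By Lemma \ref{fill}(ii), every arc of its curve contains a {\it filled disc}, on which the density is $\varrho$. If a finite sum of strands is at most $\varrho\,\Leb$, no strand meets a filled disc of another. Consequently:
\begin{equation}\label{disj}
\text{the supports of two disjoint groups of these strands share no open set.}
\end{equation}

\begin{lemma}\label{fourier}
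Let $\nu_1,\ldots,\nu_k$ be nonempty finite sums of strands. Let $d_1,\ldots,d_k:\R^2\to\R^2$ be distinct polynomial maps vanishing at $0$. Suppose that the measures $\sum_i\nu_i(\cdot-d_i(w))$, $|w|\le1$, are all invariant under translations along one line. If some $\nu_i$ is supported in a half-plane $H$, then its support is a translate of $\overline H$.
\end{lemma}

\begin{proof}
The $\nu_i$ have bounded densities, so they are tempered. Off a line through $0$ we have $\sum_ie(-\xi\cdot d_i(w))\,\widehat\nu_i(\xi)=0$. Let $\xi_0$ avoid this line and the proper subspaces $\{\xi:\xi\cdot(d_i-d_{i'})\equiv0\}$, $i\ne i'$. The functions $w\mapsto e(-\xi_0\cdot d_i(w))$ are exponentials of polynomials with nonconstant differences, so they are linearly independent. Suitable values $w_1,\ldots,w_k$ therefore give a linear system that is invertible near $\xi_0$. Hence every $\widehat\nu_i$ vanishes near $\xi_0$.

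So $\widehat\nu_i$ is supported on finitely many lines through $0$, and $\nu_i$ is annihilated by a product of directional derivatives. A derivative transverse to $\partial H$ is injective on distributions supported in $H$, so such factors can be removed. Being bounded, $\nu_i$ is thus invariant along $\partial H$. Each strand projects along $\partial H$ to an unbounded interval, which gives the result.
\end{proof}

\noindent{\bf A.3.} Fix $Z\in\Omega$. Take a disc $\Delta$ and an open ball $\mathcal V$ of parameters about $0$ as in Lemma \ref{fill}(ii), with $I=[0,1]$. For $t\in\mathcal V$ the curve $Z(\cdot;t)$ covers $\Delta$, and visits it only during $[0,1]$.

Let $(z_j,t_j)\to(z,t)\in\Delta\times\mathcal V$ and $r_j\to0$. Consider a sequence of times $a_j$ with $|Z(a_j;t_j)-z_j|=O(r_j)$. After extraction it defines a strand $\mu_Y(\cdot-\zeta)$, where
$$Y=\lim D_{r_j}\sigma_{a_j}\tau_{t_j}Z,\qquad\zeta=\lim\big(Z(a_j;t_j)-z_j\big)/r_j .$$
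Call two sequences separated if $|a_j-a_j'|/r_j^2\to\infty$. The strands of pairwise separated sequences add up to at most $\varrho\,\Leb$, so their number is bounded, by (\ref{thick}). In particular $z$ has finitely many preimages under $Z(\cdot;t)$.

Any separated family can thus be completed, after extraction, to one that cannot be enlarged along any subsequence. For each $R$, every time mapped within $Rr_j$ of $z_j$ is then at distance $O_R(r_j^2)$ from the family. So its strands add up to exactly $\varrho\,\Leb$. We call such a family a {\it blow-up} at $(z,t)$. By (\ref{comm}), changing $t_j$ by $o(1)$ does not change the limits $Y$.

The {\it velocity} of a time $s$ is the matrix $\nabla_tZ(s;t)$. The velocity of a strand is that of the preimage $\lim a_j$ of $z$. We call $(z,t)$ a {\it slip} if the preimages of $z$ do not all have the same velocity.

\begin{lemma}\label{slip}
At a slip there are exactly two velocities. In every blow-up where both occur, the two corresponding sums of strands are the restrictions of $\varrho\,\Leb$ to complementary half-planes. The direction of their boundary depends only on the slip.
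\end{lemma}

\begin{proof}
Take a blow-up with at least two distinct velocities $M_i$, and let $\nu_i$ be the sum of the strands of velocity $M_i$. Replace $t_j$ by $t_j+r_jw$. Velocities are bounded on $[0,1]$, so the same sequences still form a blow-up, and
$$\sum_i\nu_i(\cdot-M_iw)=\varrho\,\Leb\qquad\text{for all }w\in\R^2 .$$
For $i\ne i'$, choose a nonzero vector $\mathbf e$ in the image of $M_i-M_{i'}$. No translate along $\mathbf e$ of a strand of $\nu_{i'}$ meets a filled disc of $\nu_i$. These translates cover an open half-plane bounded by a line parallel to $\mathbf e$. So $\nu_i$ is supported in the complementary half-plane.

By Lemma \ref{fourier}, the support of each $\nu_i$ is a half-plane. By (\ref{disj}) there are only two of them, and they are complementary. Finally, all the velocities occur in a blow-up with $(z_j,t_j)=(z,t)$.
\end{proof}

Plane-filling curves always have triple points \cite{hahn}. We need one that is a slip.

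\begin{lemma}\label{triple}
There is a slip $(z,t)$ at which two distinct preimages of $z$ have the same velocity.
\end{lemma}

\begin{proof}
A disc does not embed in $\R$, so there are $a\ne b$ with $Z(a;0)=Z(b;0)\in\Delta$. Put $F=Z(b;\cdot)-Z(a;\cdot)$.

Suppose first that there is no slip. Let $t$ be small, with $r=|F(t)|>0$. The segment from $Z(a;t)$ to $Z(b;t)$ lies in $\Delta$. By (\ref{holder}) and Lemma \ref{fill}(i), its preimage is covered by at most $C$ closed intervals of length $r^2$. On each of them the velocity varies by at most $Cr$. Their images cover the segment, which is connected, and the velocities agree wherever two images meet on it. Hence $|\nabla F(t)|\le C|F(t)|$. This also holds when $F(t)=0$. Gronwall's lemma gives $F=0$ near $0$, contrary to Lemma \ref{fill}(iii) and analyticity.

So there is a slip $(z,t)$. Let $I$ and $J$ be compact neighbourhoods of its two groups of preimages, so small that no time of $I$ has the velocity of a time of $J$. The sets $P=Z(I;t)$ and $P'=Z(J;t)$ cover a small open disc $\Delta'\subset\Delta$ about $z$. Because of the filled discs, neither set contains $\Delta'$, and no subinterval of $I$ is mapped into $P'$.

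Thus $P\cap P'$ separates $\Delta'$, so it contains a nontrivial continuum $\Gamma\subset\Delta'$. Every point of $\Gamma$ is a slip. If each had only one preimage in $I$, the inverse map would be continuous and would send $\Gamma$ onto a subinterval of $I$, which is excluded. So some point of $\Gamma$ has two preimages in $I$ and one in $J$. The first two have the same velocity, by Lemma \ref{slip}.
\end{proof}

\noindent{\bf A.4.} Take the slip of Lemma \ref{triple}. Replacing $Z$ by $\tau_tZ$, we may assume $t=0$. Let $a\neq a'$ be preimages of $z$ with the same velocity, which we call the first velocity. Let $J$ be a small compact neighbourhood of the preimages with the second velocity.

Take a blow-up with $(z_j,t_j)=(z,0)$. Let $a_{1,j},\ldots,a_{k,j}$ be its sequences of the first velocity, chosen with $a_{1,j}=a$ and $a_{2,j}=a'$. By Lemma \ref{slip}, their strands $\mu_1,\ldots,\mu_k$ add up to $\varrho\,\Leb|_H$ for a half-plane $H$. We have $0\in\partial H$, because $z$ has preimages of both velocities.

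Put $F_{i,j}=Z(a_{i,j};\cdot)-Z(a;\cdot)$. Let $\delta_j\le1$ be the largest radius such that, for all $|t|\le\delta_j$,
\begin{equation}\label{stop}
\max_i|F_{i,j}(t)-F_{i,j}(0)|\le r_j\qquad\text{and}\qquad\mathrm{dist}\big(Z(a;t),Z(J;t)\big)\le r_j .
\end{equation}
By Lemma \ref{fill}(iii) and analyticity, $Z(a';\cdot)-Z(a;\cdot)$ vanishes at $0$ to some finite order $n$. Hence $\delta_j^n=O(r_j)$, so $\delta_j\to0$ and $\delta_j^{n+1}=o(r_j)$. By Taylor's formula and (\ref{holder}), after extraction,
$$\big(F_{i,j}(\delta_jw)-F_{i,j}(0)\big)/r_j\longrightarrow d_i(w)$$
uniformly on $|w|\le1$. The $d_i$ are polynomial maps vanishing at $0$, and $d_1=0$.

Let $w_j\to w$ with $|w_j|\le1$. Complete the same $k$ sequences to a blow-up with $t_j=\delta_jw_j$ and $z_j=Z(a;t_j)$. Both velocities occur, by (\ref{stop}). So the strands of the first velocity add up to $\varrho\,\Leb|_{H_w}$, where $H_w$ is a half-plane with boundary parallel to $\partial H$. They include the $\mu_i(\cdot-d_i(w))$, which already have mass $\varrho\pi R^2/2-O(R)$ in $B_R$. By (\ref{thick}) there is no room for another strand, so
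\begin{equation}\label{last}
\sum_i\mu_i(\cdot-d_i(w))=\varrho\,\Leb|_{H_w},\qquad|w|\le1.
\end{equation}

Suppose that all the $d_i$ vanish. Choose $w_j$ so that one of the inequalities (\ref{stop}) is an equality at $t=\delta_jw_j$. For large $j$ it must be the second. But $H_w=H$, so $0$ lies in the support of a strand of the second velocity. The distance in (\ref{stop}) is then $o(r_j)$ along a subsequence, a contradiction.

So, when the $\mu_i$ are grouped according to $d_i$, there are at least two groups. By (\ref{last}) and Lemma \ref{fourier}, the support of each group is a translate of $\overline H$. Two such supports share an open set, contrary to (\ref{disj}). Therefore (\ref{trans}) is impossible. \hfill$\Box$

\end{document}
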